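# Double Scaling Limit in the Planar Coulomb Gas: Universality at Double Points and Cusps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional Coulomb gas, with a general real analytic, strictly subharmonic potential and at any inverse temperature $\beta>0$, has a scaling limit at every double point and every cusp of the droplet. The limit depends only on $\beta$ and on the order of the singularity. For random normal matrices ($\beta=2$) the double scaling limit at a generic double point is given by the Painlevé II kernel of Bleher and Its, and the limit at a generic cusp by the kernel of the second member of the Painlevé I hierarchy. The proof reduces the planar gas to a log-gas on an interval and shows that the latter forgets its boundary conditions.

## 1. Introduction

The subject of this paper is the critical behavior of the planar Coulomb gas, the probability distribution
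$$
Z^{-1}\prod_{i<j}|z_i-z_j|^\beta\exp\Big(-\frac{\beta N}{2}\sum_{j=1}^nQ(z_j)\Big)\,d^2z_1\cdots d^2z_n \tag{1.1}
$$
on $\mathbb C^n$, as $n,N\to\infty$ with $n/N\to1$. For $\beta=2$ this is the eigenvalue distribution of the normal matrix model. We assume that $Q:\mathbb C\to\mathbb R\cup\{+\infty\}$ is lower semicontinuous and finite on some open set, and that $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$.

Write $U^\sigma(z)=\int\log|z-w|\,d\sigma(w)$. The particles condense on the *droplet* $S$, the compact support of the equilibrium measure $\mu$ of $Q$. We assume that $Q$ is $C^2$ near $S$. Then (see [ST]), with $\Delta=\partial_x^2+\partial_y^2$,
$$
d\mu=\frac{\Delta Q}{4\pi}\,\mathbf 1_S\,d^2z,\qquad \zeta_0:=\tfrac12Q-U^\mu-\mathrm{const}\ \ge0\ \text{ a.e.},\qquad \zeta_0=|\nabla\zeta_0|=0\ \text{ on }S. \tag{1.2}
$$

*Singular points of the droplet.* Let $p\in\partial S$, and assume that $Q$ is real analytic near $p$ and $\Delta Q(p)>0$. By Sakai's theorem [Sa1] (see [AKMW] for its application to droplets), either $\partial S$ is an analytic arc near $p$, or $p$ is a double point or a cusp. In the latter two cases we call $p$ *singular*. After a rigid motion taking $p$ to $0$, we then have, in a small square $\mathcal U=(-r_0,r_0)^2$,
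$$
S\cap\mathcal U=\big\{x+iy:\ x\in\mathcal J,\ |y-\gamma(x)|\le\tfrac12|x|^a\tau(x)\big\}. \tag{1.3}
$$
Here $\gamma$ and $\tau$ are analytic, $\gamma(0)=\gamma'(0)=0$, $\tau(0)>0$, and for some integer $k\ge1$,

- at a *double point*, $\mathcal J=(-r_0,r_0)$ and $a=2k$;
- at a *cusp*, $\mathcal J=[0,r_0)$ and $a=2k+\frac12$.

For a cusp, (1.3) is obtained by writing Sakai's analytic parametrization with $x=t^2$ and splitting $y(t)$ into even and odd parts. The remaining half-integers $a=\frac32,\frac72,\dots$ do not occur; see [Sa2] for constant $\Delta Q$, and Step 2 of Section 6 in general. We call $a$ the *order* of $p$, and we put
$$
\lambda=\tfrac12\Delta Q(0),\qquad c_*=\frac{\lambda\tau(0)}{2\pi},\qquad \ell=(c_*N)^{-1/(a+1)}. \tag{1.4}
$$
The mass of $\mu$ per unit length near $p$ is asymptotic to $c_*|x|^a$, so $\ell$ is the spacing of the particles at $p$.

*The problem.* Singular points appear when the droplet, growing with $n/N$, changes its topology or develops a sharp tip. The analogous event in the Hermitian matrix model is the merging of two cuts. For the quartic model Bleher and Its [BI] proved that this transition has a double scaling limit, with the kernel
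$$
K^{\mathrm{II}}(u,v;s)=\frac{\Phi^1(u)\Phi^2(v)-\Phi^1(v)\Phi^2(u)}{\pi(u-v)},\qquad
\frac{d\vec\Phi}{du}=\begin{pmatrix}4uq&4u^2+s+2q^2+2q'\\-4u^2-s-2q^2+2q'&-4uq\end{pmatrix}\vec\Phi. \tag{1.5}
$$
Here $q(s)$ is the Hastings–McLeod solution of $q''=sq+2q^3$, and $\vec\Phi=(\cos\phi,-\sin\phi)^T+O(u^{-1})$ as $u\to\pm\infty$, where $\phi=\frac43u^3+su$. Claeys and Kuijlaars [CK] extended this to general real analytic potentials.

Physicists predicted that the same Painlevé transcendents govern the singular points of planar droplets [TBAZW], [LBW]. A general $Q$, however, has no known $2\times2$ Riemann–Hilbert problem, and for $\beta\ne2$ there is no determinantal structure at all. We prove the prediction for general $Q$, and we show that the underlying universality holds at every temperature.

*Formulation of the main results.* By a *profile* we mean one of the functions
$$
\rho(\xi)=\xi^{2k}+s\quad(s\in\mathbb R),\qquad \rho(\xi)\equiv1,\qquad \rho(\xi)=\xi^{2k+1/2}\,\mathbf 1_{\xi>0}. \tag{1.6}
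$$
For every profile and every $\beta>0$ we construct in Section 7 a point process $\Pi_\beta[\rho]$ on $\mathbb R$. It is the infinite volume limit of the one-dimensional log-gas in a neutralizing background of density $\rho$. Its number of points in $[0,t]$ is asymptotic in probability to $\int_0^t\rho$ as $t\to\infty$.

Let $\widehat\Pi_\beta[\rho]$ be the process in $\mathbb R^2$ obtained by giving each point of $\Pi_\beta[\rho]$ an independent standard Gaussian second coordinate. We rescale the gas (1.1) around an abscissa $x_N$ by
$$
X_N=\sum_{z_j=x_j+iy_j\in\,\mathcal U}\delta_{(\xi_j,\eta_j)},\qquad \xi_j=\frac{x_j-x_N}{\ell},\qquad \eta_j=\sqrt{\beta\lambda N}\,\big(y_j-\gamma(x_j)\big). \tag{1.7}
$$
Convergence of point processes is in distribution, for the vague topology.

**Theorem 1.1.** *Let $\beta>0$, and let $p$ be a singular point of order $a$. Let $\rho=\xi^a$ if $p$ is a double point and $\rho=\xi^a\mathbf 1_{\xi>0}$ if it is a cusp. If $n=N$ and $x_N=0$, then $X_N\to\widehat\Pi_\beta[\rho]$. For $0\le f\in C_c^1(\mathbb R^2)$, the Laplace functional $\mathbf E\exp(-\int f\,dX_N)$ converges at the rate $O((\log N)^{-1/2})$.*

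For the double scaling limit, let $\omega$ be the harmonic measure of $S$ seen from infinity, and let $\omega_0=\lim_{r\to0}\omega(\{|z-p|<r\})/2r$.

**Theorem 1.2.** *Let $\beta>0$. Assume that $Q$ is real analytic with $\Delta Q>0$ near $\partial S$, that $\zeta_0>0$ off $S$, and that the only singular point is a double point $p$ of order $a$. If $x_N=0$ and $(n-N)\ell\to t\in\mathbb R$, then $X_N\to\widehat\Pi_\beta[\xi^a+\omega_0t]$.*

For a generic double point, $a=2$, this is the regime $n/N=1+O(N^{-2/3})$, $\ell\asymp N^{-1/3}$.

**Theorem 1.3.** *In the variable $u=(\pi/4)^{1/3}\xi$, the process $\Pi_2[\xi^2+s]$ is determinantal with the kernel $K^{\mathrm{II}}\big(u,v;(2\pi)^{2/3}s\big)$. After a reflection and a dilation, $\Pi_2[\xi^{5/2}\mathbf 1_{\xi>0}]$ is determinantal with the kernel $K^{\mathrm{crit,III}}(u,v;0,0)$ that Claeys and Vanlessen [CV] built from the pole-free solution of $P_{\mathrm I}^2$.*

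The last theorem describes the part of the droplet that is far from $p$ on the scale (1.4) but still thinner than $N^{-1/2}$.

**Theorem 1.4.** *Let $\beta>0$ and $n=N$, and let $p$ be a singular point of order $a$. Let $x_N\in\mathcal J$ satisfy $N^{-\frac1{a+1}+\epsilon}\le|x_N|\le N^{-\frac1{2a}-\epsilon}$ for some $\epsilon>0$, and use $\ell=(c_*N|x_N|^a)^{-1}$ in (1.7). Then $X_N\to\widehat\Pi_\beta[1]$, and $\Pi_\beta[1]$ is the $\mathrm{Sine}_\beta$ process of [VV] with unit intensity.*

*Remark.* For $\beta=2$, universality is known in the bulk [AHM] and on regular boundaries [HW]. At a singular point, Ameur, Kang, Makarov and Wennman [AKMW] showed that the limit on the usual scale $N^{-1/2}$ is empty.

The closest result to ours is due to Krüger, Lee and Yang [KLY]. They treated $\beta=2$ and the potential $|z|^2-2c\log|z-z_0|$, which admits the Riemann–Hilbert analysis of [BBLM]. They discovered the anisotropic scaling and obtained the kernel (1.5) times a Gaussian; their constants agree with Theorems 1.2 and 1.3. They also obtained the sine kernel at distances $N^{-\tau}$ from $p$ for $\frac14<\tau<\frac3{10}$, and they expected it for all $\frac14<\tau<\frac13$. That is the range of Theorem 1.4 when $a=2$.

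We know of no earlier limit theorem on the scale (1.4) for a general $Q$, for a cusp, or for $\beta\ne2$. On the other hand, [KLY] prove uniform convergence of kernels, while we prove convergence of point processes. We do not treat the crossover $|x_N|\asymp N^{-1/(2a)}$, where the gas becomes two-dimensional, or the double scaling limit at a cusp.

*The method.* The proof has three parts.

First, the potential of the gas is within a power of $\log N$ of its equilibrium value, whatever the shape of the droplet. The proof combines the random Lagrange polynomials of Ameur [Am] and Ameur–Romero [AR] with a maximum principle argument of the kind used by Blatt [Bl] for zeros of polynomials.

Second, given the other particles, those in a mesoscopic window around $p$ are close in total variation to a log-gas on an interval with independent Gaussian ordinates.

Third, this log-gas forgets its boundary conditions. Conditioning on a window and interpolating between boundary conditions are ideas of [BEY] and [EY]. Their comparison theorems rely on convexity, which fails where the density vanishes, and the recent uniqueness theorems [BH], [As] concern the sine and Airy processes. We use loop equations [Jo] inside the window and the FKG inequality at its ends. This leaves one real parameter, the phase. We eliminate it by a logarithmic cutoff of Mermin–Wagner type, combined with a periodicity that comes from relabeling the particles.

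*Plan of the paper.* Section 2 contains the potential estimate. Section 3 introduces a class of gases on an interval and states a comparison theorem, which is proved in Sections 4 and 5. Section 6 reduces the planar gas to this class. In Section 7 we construct $\Pi_\beta[\rho]$ and prove the convergence statements, and in Section 8 we identify the limits. Two computations are placed in Appendices A and B.

## 2. Rigidity of the Potential

Throughout, $\beta$ is fixed and $L$ is a large parameter, which for (1.1) will be a small power of $N$. We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le C(\log L)^CY$. An event is *overwhelming* if its complement has probability $O(L^{-A})$ for every $A$. All conclusions are uniform over families in which the constants in the hypotheses are uniform. We fix an even smooth function $0\le\chi\le1$, equal to $1$ on $[-\frac12,\frac12]$ and to $0$ off $[-1,1]$, and put $\chi_r(x)=\chi(x/r)$.

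Let $D$ be an interval or a planar domain. The *gas* $(n,D,W)$ is the probability measure on $D^n$ with density proportional to $\prod_{i<j}|z_i-z_j|^\beta\prod_je^{-\beta W(z_j)}$. Let $L\le n\le L^C$. A positive, compactly supported measure $\sigma$ is a *background* for the gas if
$$
n-\sigma(\mathbb C)\prec1,\qquad \sigma(\{|w-z|<r\})\le L^Cr^{1/2}\quad\text{for all }z,r, \tag{2.1}
$$
and if, for a suitable constant, the function $\zeta=W-U^\sigma-\mathrm{const}$ has two properties:

- $\zeta\ge-O_\prec(1)$ almost everywhere in $D$;
- every point of $\operatorname{supp}\sigma$ is the center of an interval (in the planar case, a disc) of radius $L^{-C}$ that lies in $D$ and on which $\zeta\prec1$.

**Lemma 2.1.** *Let $D\subset\{|z|\le L^C\}$ and let $\sigma$ be a background. With overwhelming probability, for all $j$ and all $|z|\le L^C$,*
$$
\zeta(z_j)\prec1,\qquad U(z):=\sum_i\log|z-z_i|-U^\sigma(z)\prec1+\log^+\frac1{\min_i|z-z_i|}. \tag{2.2}
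$$

*Proof.* Multiplying $\sigma$ by $n/\sigma(\mathbb C)$ changes $U^\sigma$ by $O_\prec(1)$ on $\{|z|\le L^C\}$. So we assume that $\sigma(\mathbb C)=n$, and then $U(\infty)=0$. Let $\Lambda\ge\log L$, $\Lambda\prec1$, dominate the error terms in the definition of a background. By (2.1), $U^\sigma$ is Hölder continuous with constant $L^C$.

Put $U_j(z)=U(z)-\log|z-z_j|$. The functions $U$ and $U_j$ are subharmonic off $\operatorname{supp}\sigma$, so they attain their maxima $M$ and $M_j$ on $\operatorname{supp}\sigma$. In particular $M\ge0$ and $M_j\ge M-C\Lambda$.

Given the other particles, $z_j$ has the density $p_j=Z_j^{-1}e^{\beta(U_j-\zeta)}$. Integrating near a maximum point of $U_j$ gives $Z_j\ge e^{\beta M_j-C\Lambda}$. In the plane this follows from the subharmonicity of $\prod_{i\ne j}|z-z_i|^\beta$. On the line it follows from Markov's inequality: a polynomial of degree at most $n$ on an interval of length $l$ exceeds half its maximal modulus on a subinterval of length $l/4n^2$. Hence
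$$
p_j\le e^{C\Lambda}\,e^{\beta(U_j-M_j-\zeta)}\le e^{C\Lambda-\beta\zeta}. \tag{2.3}
$$
So $p_j\le e^{C\Lambda}$, and with overwhelming probability all distances between particles exceed $e^{-\Lambda^2}$. Also, the event $p_j(z_j)\le e^{-\Lambda^2}$ has probability at most $|D|e^{-\Lambda^2}$. Off these events (2.3) gives
$$
\zeta(z_j)\le C\Lambda^2,\qquad U_j(z_j)\ge M-C\Lambda^2 .
$$

On the disc $|z-z_j|\le e^{-2\Lambda^2}$ we have $U_j=U_j(z_j)+o(1)$, so $U\ge M-C\Lambda^2$ on its boundary. Outside these $n$ discs, infinity included, $U$ is superharmonic. Therefore $M-C\Lambda^2\le U\le M$ there, and $z=\infty$ gives $M\le C\Lambda^2$. This proves (2.2) outside the discs. Inside them it follows from $U=U_j(z_j)+\log|z-z_j|+o(1)$. ∎

The bound (2.3) does not require $D$ to be bounded. In our applications to gases on $\mathbb C$ or $\mathbb R$ we have $\zeta\ge cN\log|z|$ for large $|z|$. Thus all particles lie in a fixed large disc with overwhelming probability, and we restrict the gas to that disc without further comment.

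**Lemma 2.2.** *Assume (2.2), and let $L^{-C}\le h\le1\le T\le L$. Suppose that, within the square $[-4T,4T]^2$, the particles and $\operatorname{supp}\sigma$ lie in the strip $|y|\le h$. Suppose also that each piece of the strip of length $h$ has $\sigma$-mass $O_\prec(1)$. Then for $-T\le t_1<t_2\le T$, the number of particles in $[t_1,t_2]\times[-h,h]$ differs from the $\sigma$-mass of this set by $O_\prec(1)$.*

*Proof.* Let $\phi$ be an upper or a lower approximation of $\mathbf 1_{[t_1,t_2]}$, smoothed on the scale $h$. Choose a smooth function $r(x)\asymp h+\operatorname{dist}(x,\{t_1,t_2\})$ with $2h\le r\le4T$ and $|r'|+r|r''|\le C$ on $\operatorname{supp}\phi$. The function $f=\phi(x)\chi(y/r(x))$ equals $\phi$ on the strip, and $|\Delta f|\le Cr(x)^{-2}\mathbf 1_{|y|\le r(x)}$. Hence $\|\Delta f\|_{L^1}\le C\log L$, and
$$
\sum_jf(z_j)-\int f\,d\sigma=\frac1{2\pi}\int U\Delta f\prec1 .
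$$
The logarithmic singularities of $U$ are harmless here because $|\Delta f|\le L^C$. ∎

## 3. The Model Gas on an Interval

Fix a profile $\rho$, and let $\alpha\in\{2k,\,0,\,2k+\frac12\}$ be its degree. We call the first two profiles in (1.6) *two-sided* and the third *one-sided*. All estimates will be uniform for bounded $s$. We use the *window coordinate* $x=\xi/L$ and put
$$
\rho_L(x)=L\rho(Lx),\qquad K=L^{\alpha+1}.
$$
Let $b_\pm=\pm1+O_\prec(K^{-1})$, and define:

- in the two-sided case, $I=J=(b_-,b_+)$ and $w(x)=(x-b_-)(b_+-x)$;
- in the one-sided case, $J=(0,b_+)$, $I=(-r,b_+)$ with $r\asymp L^{-1/2}$, and $w(x)=b_+-x$.

Let $d=d(x)$ be the distance from $x$ to the zeros of $w$, and let
$$
V(x)=\int_J\log|x-t|\,\rho_L(t)\,dt,\qquad x\in J. \tag{3.1}
$$
In the one-sided case $V$ continues analytically through $0$, and we use this continuation on $I$. Indeed, for half-integer $\alpha$, the function $\int_Jt^\alpha(z-t)^{-1}dt-\pi(-z)^\alpha/\sin\pi\alpha$ has no jump near $0$, and the two boundary values of $(-z)^\alpha$ on $J$ add up to zero. It follows that
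$$
V(x)-\int_J\log|x-t|\,\rho_L(t)\,dt=\frac{\pi K|x|^{\alpha+1}}{(\alpha+1)\sin\pi\alpha},\qquad x<0. \tag{3.2}
$$
For our profiles $\sin\pi\alpha=1$.

We call the gas $(n,I,W)$ *admissible* if $W=V-\log w+e+\mathrm{const}$, with $e(0)=0$, and

- **(A1)** $n-\int_J\rho_L\prec1$;
- **(A2)** $e^{(m)}\prec d^{-m}$ for $1\le m\le4$, and $|e(x)-e(x')|\le L^C|x-x'|^{1/2}$;
- **(A3)** $W''\ge c\,d^{-2}-CK$, with $c>0$.

Condition (A2) implies that $e\prec1$. The gas is *normalized* if $b_\pm=\pm1$. For fixed $n$ and $I$ the admissible potentials form a convex set.

The basic examples are the normalized *reference gases*
$$
W^\theta=V-\log w+\pi\theta x,\qquad\theta\prec1, \tag{3.3}
$$
where we take $\theta=0$ and $r=L^{-1/2}$ in the one-sided case. To check (A3), let $V_2$ be defined like $V$, from the density $\rho_L\mathbf 1_{[-2,2]}$. Then $V_2''=O(K)$ on $I$, and $V''=V_2''+\int_{[-2,2]\setminus J}(x-t)^{-2}\rho_L\,dt\ge-CK$.

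Write $\mathcal N(f)=\sum_if(x_i)$ and $\nu=\sum_i\delta_{x_i}-\rho_L\mathbf 1_Jdx$.

**Lemma 3.1.** *For an admissible gas there is $\Lambda\prec1$ such that the following event $\mathcal R$ is overwhelming: $|\nu((-\infty,t])|\le\Lambda$ for all $t$ and, in the one-sided case, $\min_i x_i\ge-\Lambda/L$. Moreover, each particle has density at most $L^Cd^\beta$.*

*Proof.* Let $\sigma$ be the positive part of $\rho_Ldx$, restricted to $J\cap\{d\ge1/K\}$. The discarded part has total mass $O(1)$ and potential $O(\log L)$. By (A1), (A2) and (3.2), $\sigma$ is a background. Lemma 2.2 gives the bound on $\nu$, and the bound $\zeta(x_i)\prec1$ together with (3.2) gives the bound on $\min_i x_i$.

The conditional density of one particle is proportional to $w^\beta|P|^\beta e^{-\beta(V+e)}$, where $P$ is a polynomial. The function $V+e$ oscillates by at most $1$ on intervals of length $L^{-C}$. So Markov's inequality, used as before, gives the last claim. ∎

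In the one-sided case, changing $r$ by a bounded factor therefore has a negligible effect, and we take the same $r$ in any two gases that we compare. On $\mathcal R$, integration by parts gives
$$
\mathcal N(f)=\mathrm{const}+O_\prec(\|f'\|_{L^1(I)}),\qquad\int f\,d\nu\prec\|f\|_\infty+\|f'\|_\infty,\qquad\iint g\,d\nu\,d\nu\prec\|g\|_{C^2}. \tag{3.4}
$$

*Observables.* Let $\delta$ be the power of $2$ in $(\frac12L^{-\epsilon_0},L^{-\epsilon_0}]$, where $\epsilon_0=10^{-4}/(\alpha+1)$. Put $\delta_1=\delta^{20}$ and $\delta_2=\delta_1^7$, so that $\delta_2^{-\alpha-9}\le L^{1/4}$ for large $L$.

Fix a constant $B$. We call $F=\Psi(\mathcal N(\varphi))$ *concentrated* if $\Psi,\varphi\in C^1(\mathbb R)$, $\varphi(\pm\infty)=0$, and
$$
|\Psi'|\le B,\qquad\int|\varphi'|\le B,\qquad|\varphi'(x)|\le B\min(L,\ \delta_1^3x^{-2}). \tag{3.5}
$$
Such an $F$ equals $\mathrm{const}+O_\prec(1)$ on $\mathcal R$, and its total oscillation is $O(n)$. We call $F$ *microscopic* if, in addition, $|\Psi|\le B$ and $\varphi$ vanishes for $|x|\ge L^{-3/4}$. In the variable $\xi$, this asks that $\varphi$ be supported in $|\xi|\le L^{1/4}$, with derivative bounded by $B$ in $L^1$ and in $L^\infty$.

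For a function $g$ on $(-1,1)$ we define its *phase*
$$
\vartheta(g)=\frac1{\pi^2}\,\mathrm{p.v.}\!\int_{-1}^1\frac{g(t)\,dt}{t\sqrt{1-t^2}}. \tag{3.6}
$$
It vanishes on even functions, and $\vartheta(W^\theta)=\theta$. In the one-sided case we set $\vartheta\equiv0$.

**Lemma 3.2.** *Every admissible gas is the image of a normalized admissible gas, with potential $\widehat W$, under a Möbius map $T$ such that $T(x)-x\prec|x|/K$. The expectations of a concentrated observable in the two gases differ by $O(\delta)$. In the two-sided case,*
$$
\vartheta(\widehat W)=\vartheta(e\circ T)-\frac12\Big(\int_0^{b_+}\rho_L-\int_{b_-}^0\rho_L\Big)+O_\prec(K^{-1}). \tag{3.7}
$$

The proof is in Appendix A. We can now state the comparison theorem.

**Theorem 3.3.** *The expectations of a microscopic observable in any two admissible gases, with the same $\rho$ and $L$, differ by $O((\log L)^{-1/2})$.*

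## 4. Response to a Change of the Boundary Conditions

In this section the gas is admissible and normalized, and $F$ is concentrated. Put
$$
\mathcal Hu(x)=\mathrm{p.v.}\!\int\frac{u(t)}{x-t}\,dt,\qquad\psi[x,t]=\frac{\psi(x)-\psi(t)}{x-t}.
$$
Let $\psi\in C^3(\bar I)$ vanish near $0$ and off $\bar J$. The density of the gas vanishes at the zeros of $w$, so integration by parts gives the loop equation
$$
\operatorname{Cov}(G,\mathcal A_\psi)=\frac1\beta\,\mathbf E\sum_i\psi(x_i)\,\partial_iG,\qquad
\mathcal A_\psi=\mathcal N(\psi W')-\frac12\sum_{i,j}\psi[x_i,x_j]+\Big(\frac12-\frac1\beta\Big)\mathcal N(\psi'), \tag{4.1}
$$
for every $G\in C^1(\bar I^n)$. With $u=\psi\rho_L\mathbf 1_J$ we have
$$
\int_J\psi[x,t]\,\rho_L(t)\,dt=\psi(x)V'(x)-\mathcal Hu(x),\qquad x\in I. \tag{4.2}
$$

**Lemma 4.1.** *Let $u$ be supported in $\{x\in J:|x|\ge\delta_2,\ d\ge\delta_2\}$, with $\|u\|_{C^3}\le\delta_2^{-4}$. Then*
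$$
\operatorname{Cov}\big(F,\mathcal N(\mathcal Hu)\big)=\frac1\beta\,\mathbf E\sum_i\frac{u(x_i)}{\rho_L(x_i)}\,\partial_iF+O(L^{-1/2}).
$$

*Proof.* Take $\psi=u/\rho_L$, so that $\|\psi\|_{C^3}\le CK^{-1}\delta_2^{-\alpha-7}$. By (4.2),
$$
\mathcal A_\psi=\mathrm{const}+\mathcal N(\mathcal Hu)+\int\Big[\psi(W'-V')+\Big(\frac12-\frac1\beta\Big)\psi'\Big]d\nu-\frac12\iint\psi[x,t]\,d\nu\,d\nu .
$$
By (A2) and (3.4), the two integrals are $O_\prec(K^{-1}\delta_2^{-\alpha-9})$ on $\mathcal R$. They are $O(L^C)$ everywhere. Now apply (4.1). ∎

Near the ends of the window the boundary conditions are rough, and this argument gives nothing. There we use monotonicity.

**Lemma 4.2.** *Let $f\in C^1(I)$ be supported in $\{d\le\delta\}$, with $|f|\le1$ and $|f'|\le1/d$. Then $\operatorname{Cov}(F,\mathcal N(f))\prec\delta^{1/2}$.*

*Proof.* It suffices to treat the right end, so let $d=1-x$.

*A correlation inequality.* Order the particles. Then $\mathcal R$ is the intersection of $\{x_1<\dots<x_n\}$ with a product of intervals. It is convex, and it is closed under coordinatewise maxima and minima. On $\mathcal R$ the density $p$ satisfies $p(x\vee x')p(x\wedge x')\ge p(x)p(x')$, because each factor $(x_j-x_i)^\beta$ does. By the continuous FKG inequality [KR], increasing functions are nonnegatively correlated under the gas conditioned on $\mathcal R$.

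We use this in Newman's form [Ne]. If $|\partial_iF|\le\partial_i\Phi$ and $|\partial_iG|\le\partial_i\Gamma$ on $\mathcal R$ for all $i$, then
$$
|\operatorname{Cov}_{\mathcal R}(F,G)|\le\operatorname{Cov}_{\mathcal R}(\Phi,\Gamma). \tag{4.3}
$$
Indeed, $\operatorname{Cov}_{\mathcal R}(\Phi+F,\Gamma\mp G)+\operatorname{Cov}_{\mathcal R}(\Phi-F,\Gamma\pm G)\ge0$. We take $\Phi=B\sum_i\int_0^{x_i}|\varphi'|$ and $G=\mathcal N(f)$, and we build $\Gamma$ from $\mathcal A_\psi$.

*The barrier.* Let $v(t)=(1+\delta-t)^{-1/2}\mathbf 1_{t<1+\delta}$, so that $\mathcal Hv=0$ on $(-\infty,1+\delta)$. Let $\chi_+$ be a smooth step from $0$ on $(-\infty,\frac12]$ to $1$ on $[\frac34,\infty)$. Put $u=v\chi_+\mathbf 1_J$ and $\psi=u/\rho_L$. Since $u=v-v\mathbf 1_{(1,1+\delta)}-v(1-\chi_+)$, we have on $I$
$$
(\mathcal Hu)'(x)=\int_1^{1+\delta}\frac{v(t)\,dt}{(x-t)^2}+O(1)\ \ge\ \frac{\delta^{1/2}}{d(d+\delta)}-C. \tag{4.4}
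$$
Also $|\psi^{(m)}|\le CK^{-1}(d+\delta)^{-m-1/2}$ for $m\le3$. At $x=x_i$,
$$
\partial_i\mathcal A_\psi=(\psi W')'(x)-\sum_j\partial_x\psi[x,x_j]+\Big(\frac12-\frac1\beta\Big)\psi''(x). \tag{4.5}
$$
On $\mathcal R$, by (3.4) and (4.2), this equals
$$
(\mathcal Hu)'+\big(\psi(W'-V')\big)'+o(1)=(\mathcal Hu)'+O_\prec\big(K^{-1}\delta^{-1/2}d^{-2}\big)+o(1).
$$
Choose $\Lambda_1\prec1$ large enough. For $d\ge\Lambda_1/K$, (4.4) then gives $\partial_i\mathcal A_\psi\ge\frac14\delta^{-1/2}d^{-1}\mathbf 1_{d\le\delta}-C$.

For $d\le\Lambda_1/K$ we use (4.5) directly. By (A3),
$$
\psi W''\ge cK^{-1}\delta^{-1/2}d^{-2}\ge c\,\delta^{-1/2}(\Lambda_1d)^{-1}.
$$
The other terms are $O_\prec\big(\delta^{-5/2}(K^{-1}d^{-1}+\log\frac1d)\big)$, which is much smaller. So, throughout $\mathcal R$,
$$
|f'(x_i)|\le\partial_i\Gamma,\qquad\Gamma=C\Lambda_1\delta^{1/2}\big(\mathcal A_\psi+C\mathcal N(x)\big).
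$$

*Conclusion.* By Lemma 3.1, $\mathcal A_\psi$ has norm at most $L^C$ in $L^{1+\beta/2}$. The other functions in (4.3) have oscillation at most $L^C$. So the conditioning on $\mathcal R$ can be removed with a negligible error. Finally, $\operatorname{Cov}(\Phi,\mathcal N(x))\prec1$ by (3.4), and by (4.1) and (3.5),
$$
\operatorname{Cov}(\Phi,\mathcal A_\psi)\le CnK^{-1}\delta^{-1/2}\delta_1^3\le C.\qquad∎
$$

Put $Y_1=\mathcal N(\mathcal H\chi_{\delta_1})$. We have
$$
|(\mathcal H\chi_r)'(x)|\le\frac{Cr}{r^2+x^2}, \tag{4.6}
$$
so $\operatorname{Cov}(F,Y_1)\prec1$.

**Proposition 4.3.** *If $g^{(m)}\prec d^{-m}$ on $I$ for $0\le m\le4$, then*
$$
\operatorname{Cov}(F,\mathcal N(g))=\vartheta(g)\operatorname{Cov}(F,Y_1)+O(\delta^{1/3}). \tag{4.7}
$$

*Proof.* The function $g\chi(d/\delta)$ contributes $O_\prec(\delta^{1/2})$ to the left side, by Lemma 4.2, and also to $\vartheta(g)$. Subtracting it, we may assume that $\|g\|_{C^m}\prec\delta^{-m}$ for $m\le4$.

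Write $J=(j,1)$ and $q(x)=\sqrt{(x-j)(1-x)}$, and let
$$
u(x)=\frac{q(x)}{\pi^2}\int_Jg[x,t]\,\frac{dt}{q(t)}\quad\text{on }J,\qquad u=0\quad\text{off }J.
$$
Then $\mathcal Hu=g+\mathrm{const}$ on $J$. This is the classical inversion formula, which can be checked on Chebyshev polynomials. In both cases $u(0)=\vartheta(g)$.

We have $\|u'\|_{L^{3/2}}\prec\delta^{-2}$, and $\mathcal H$ is bounded on $L^{3/2}$. So in the one-sided case the variation of $g-\mathcal Hu$ on $I\setminus J$ is $O_\prec(L^{-1/6}\delta^{-2})$. By (3.4) we may replace $g$ by $\mathcal Hu$ in the covariance.

Let $x_0$ run over the set $\{0\}\cup\partial J$, and split
$$
u=u_0+u(0)\chi_{\delta_1}+u_1,\qquad u_0(x)=u(x)\Big(1-\sum_{x_0}\chi_{\delta_1}(x-x_0)\Big).
$$
The function $u_1$ is supported within $\delta_1$ of the points $x_0$, and there $u_1'\prec\delta^{-2}|x-x_0|^{-1/2}$. Hence
$$
\|(\mathcal Hu_1)'\|_{L^1(I)}\le C\|u_1'\|_{L^{3/2}}\prec\delta^{-2}\delta_1^{1/6}\le\delta,
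$$
and $u_1$ is negligible by (3.4).

Lemma 4.1 applies to $u_0$. For $x_i\in\operatorname{supp}u_0$ we have $|\partial_iF|\le C\delta_1$, and $\mathbf E\,\mathcal N(|u_0|/\rho_L)=\int|u_0|+o(1)\prec\delta^{-1}$. So $u_0$ is negligible too. The remaining term gives (4.7). ∎

## 5. Elimination of the Phase

Let $f_n(\theta)$ be the expectation of a concentrated observable $F$ in the reference gas (3.3) with $n$ particles. Here and below $n$ satisfies (A1) and $\theta\prec1$. By Proposition 4.3, in the two-sided case,
$$
f_n'(\theta)=-\beta\operatorname{Cov}_\theta(F,Y_1)+O(\delta^{1/3})\prec1. \tag{5.1}
$$
Let $W$ be normalized and admissible, and put $\theta=\vartheta(W)\prec1$. Along the segment from $W^\theta$ to $W$, the derivative of $\mathbf EF$ is $-\beta\operatorname{Cov}(F,\mathcal N(W-W^\theta))$. Since $\vartheta(W-W^\theta)=0$, Proposition 4.3 gives
$$
\mathbf E_WF=f_n(\vartheta(W))+O(\delta^{1/3}). \tag{5.2}
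$$
So the boundary conditions act only through $n$ and the phase.

**Lemma 5.1.** *In the two-sided case, $f_{n+1}(\theta)=f_n(\theta\pm\frac12)+O(\delta^{1/3})$ for both signs. In the one-sided case, $f_{n+1}(0)=f_n(0)+O(\delta^{1/3})$.*

*Proof.* In the reference gas with $n+1$ particles, condition on the position $b$ of the largest one. By Lemma 3.1, $L^{-C}\le1-b\prec K^{-1}$ outside an event of probability $O(K^{-2})$. Deleting this particle changes $F$ by $O(\delta_1^3)$. The other particles form an admissible gas with $b_+=b$ and, up to a constant,
$$
e(x)=\pi\theta x+\int_b^1\log(t-x)\,\rho_L(t)\,dt-\log(1-x).
$$
In the one-sided case we conclude by Lemma 3.2 and (5.2).

In the two-sided case we need the new phase. By (A.2) in Appendix A, $\vartheta(\log(1-\cdot))=-\frac12$. Since $\int_0^1\log(1+\varepsilon/d)\,d^{-1/2}\,\mathrm dd=O(\varepsilon^{1/2})$, it follows that $\vartheta(\log(t-T(\cdot)))=-\frac12+O_\prec(K^{-1/2})$ for $b\le t\le1$. Thus (3.7), with $b_-=-1$, gives
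$$
\vartheta(\widehat W)=\Big(\theta-\frac12\int_b^1\rho_L+\frac12\Big)+\frac12\int_b^1\rho_L+O_\prec(K^{-1/2})=\theta+\frac12+O_\prec(K^{-1/2}).
$$
Now use Lemma 3.2, (5.2) and (5.1). Conditioning on the smallest particle gives the other sign. ∎

*Proof of Theorem 3.3.* By Lemma 3.2 and (5.2), it suffices to compare reference gases. Applying Lemma 5.1 $O_\prec(1)$ times, we may assume that they have the same $n$ and that their phases lie in $[0,1]$. This settles the one-sided case.

In the two-sided case define $M\asymp\log L$ by $2^{-M}=\delta_1^3$, and put
$$
\bar\chi=\frac1M\sum_{j=M+1}^{2M}\chi_{2^{-j}},\qquad Y=\mathcal N(\mathcal H\bar\chi),\qquad u=\chi_{\delta_1}-\bar\chi .
$$
By (4.6), $Y$ is a concentrated observable. By Lemma 5.1, its expectations at $\theta=0$ and $\theta=1$ differ by $O(\delta^{1/3})$. So (5.1), applied to $Y$, gives
$$
\int_0^1\operatorname{Cov}_\theta(Y,Y_1)\,d\theta=O(\delta^{1/3}). \tag{5.3}
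$$
The function $u$ vanishes for $|x|\le\delta_2$ and satisfies the hypotheses of Lemma 4.1. That lemma and (3.4) give
$$
\operatorname{Cov}_\theta(Y,Y_1-Y)=\frac1\beta\int u\,(\mathcal H\bar\chi)'\,dx+O(L^{-1/2}).
$$
By (4.6), $\int\chi_r(\mathcal H\chi_{r'})'=O(r/r')$ for $r\le r'$, and this integral is symmetric in $r$ and $r'$. Hence the right side is $O(1/M)$. Comparing with (5.3), we obtain
$$
\int_0^1\operatorname{Var}_\theta Y\,d\theta\le\frac CM. \tag{5.4}
$$
Now let $F$ be microscopic. Then $u(x_i)\partial_iF=0$, so Lemma 4.1 allows us to replace $Y_1$ by $Y$ in (5.1). As $F$ is bounded, the Cauchy–Schwarz inequality and (5.4) give $\int_0^1|f_n'(\theta)|\,d\theta\le CM^{-1/2}$. ∎

## 6. Reduction from the Plane to the Line

We return to (1.1), which is the gas with $W=NQ/2$. We treat three cases together. For the moment we allow any half-integer $a\ge\frac32$ at a cusp.

1. For Theorem 1.1, take $\sigma=N\mu$ and $\rho$ as in that theorem.
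2. For Theorem 1.2, put $m=n-N$ and $\rho=\xi^a+m\ell\omega_0$, and take $\sigma$ from Lemma 6.1 below.
3. For Theorem 1.4, take $\sigma=N\mu$ and $\rho\equiv1$. Let $\varrho(x)=c_*|x|^a(1+O(x))$ be the density of the projection of $\mu|_{\mathcal U}$ to the real axis; it satisfies $\varrho'/\varrho=O(1/|x|)$. We use $\ell=(N\varrho(x_N))^{-1}$, which differs from the unit in the theorem by a factor tending to $1$.

In each case there is $c_0>0$ such that, for large $N$,
$$
\ell+|x_N|\le N^{-c_0},\qquad N\ell^2\ge N^{c_0},\qquad|x_N|^a\le N^{-c_0}\ell, \tag{6.1}
$$
$$
\sigma\Big(\Big\{z\in\mathcal U:\ \xi_1\le\frac{x-x_N}\ell\le\xi_2\Big\}\Big)=\int_{\xi_1}^{\xi_2}\rho+O(1),\qquad-N^{c_0}\le\xi_1<\xi_2\le N^{c_0}. \tag{6.2}
$$
In Case 1, the error in (6.2) is $O(\ell N^{(a+2)c_0})$, and in Case 3 it is $O(N^{2c_0}\ell/|x_N|)$. In both cases $\sigma$ is a background, with $\zeta=N\zeta_0$. Case 2 is covered by the following lemma, proved in Appendix B.

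**Lemma 6.1.** *In Case 2 there is a measure $\tilde\omega$ on $S$, giving mass $O(r)$ to discs of radius $r$, such that $\sigma=N\mu+m\tilde\omega$ is a background and satisfies (6.2). On bounded sets, $\zeta=N\zeta_0+O(|m|\operatorname{dist}(z,S)+\log N)$.*

**Proposition 6.2.** *Let $L=N^\kappa$, where $\kappa>0$ is sufficiently small. Up to an error $O(L^{-1/2})$ in total variation, the restriction of $X_N$ to $[-L^{1/4},L^{1/4}]^2$ is distributed as that of $\sum_i\delta_{(Lx_i,\eta_i)}$. Here $(x_i)$ is drawn from a mixture of uniformly admissible gases, and the $\eta_i$ are independent standard Gaussians, independent of $(x_i)$.*

*Proof.* Put $h=N^{-c_0/20}$. We denote by $C_*$ exponents that do not depend on $\kappa$. Finitely many of them occur, and we choose $\kappa\le c_0/100$ so small that $L^{C_*}\le h^{-1/4}$ for all of them.

*Step 1. The transversal well.* Put $R=L\ell$, $R'=L^2\ell$ and $\varepsilon=N^{-c_0/5}$. Let $\mathcal B$ be the square with center $z_N=x_N+i\gamma(x_N)$ and half-side $R'$. The subscripts "in" and "out" denote restriction to $\mathcal B$ and to its complement.

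By (1.3) and (6.1), the width of $S$ in $\mathcal B$ is $O(N^{-c_0/4}R')$. Hence $\nabla U^{\mu_{\rm in}}=O(\varepsilon R')$. The function $H_0=\frac12Q-U^{\mu_{\rm out}}$ satisfies, on the concentric square $\frac12\mathcal B$,
$$
R'|D^3H_0|\le CR'\Big(1+\int_{R'/2}^1(|x_N|+t)^a\,t^{-3}dt\Big)=O(\varepsilon).
$$
So its Hessian there is $\mathsf M+O(\varepsilon)$, where $\mathsf M$ is a constant symmetric matrix of trace $\lambda+O(\varepsilon)$.

On $S$ we have $\nabla H_0=\nabla U^{\mu_{\rm in}}=O(\varepsilon R')$, by (1.2). Compare the gradients at the points of the curve $y=\gamma(x)$ with abscissae $x_N$ and $x_N+R'/4$. This gives $\mathsf M\,(1,O(\varepsilon))^T=O(\varepsilon)$, and therefore $\mathsf M=\operatorname{diag}(0,\lambda)+O(\varepsilon)$. It follows that
$$
\zeta_0=\frac\lambda2\big(y-\gamma(x_N)\big)^2+O(\varepsilon R'^2)
$$
on $\frac12\mathcal B$. The same argument applied to $8\mathcal B$ gives this estimate on $4\mathcal B$.

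From now on we use the window coordinate $(z-z_N)/R$ and keep the same letters for all objects. Thus $\mathcal B=[-L,L]^2$, and $|\gamma|\le h/2$ on the complex disc $|x|\le4L$. Put
$$
\tilde y=y-\gamma(x),\qquad\Omega=\lambda NR^2\ge h^{-4},\qquad H=\zeta+U^{\sigma_{\rm in}}=W-U^{\sigma_{\rm out}}+\mathrm{const}.
$$
We call $\{|\tilde y|\le h\}$ *the strip*. Within $4\mathcal B$, the measure $\sigma$ is carried by the strip, and $\zeta\ge h^{-1}$ off the strip. Moreover,
$$
\partial_y^2H=\Omega(1+O(h))\ \text{ on }\tfrac12\mathcal B,\qquad\partial_yH(x,\gamma(x))=O(L^{C_*})\ \text{ for }\tfrac12\le x\le1. \tag{6.3}
$$
These statements include Case 2. There $\zeta-N\zeta_0=O(L^2)$ on $4\mathcal B$, and on $\frac12\mathcal B$ the function $mU^{\tilde\omega_{\rm out}}$ has gradient $O(L\log N)$ and Hessian $O(1)$.

*Step 2. The field along the strip.* Let $U_*(z)=\int_{-L}^L\log|z-t|\,\rho_L(t)\,dt$. Let $V_*$ be the analytic continuation of $U_*$ from $(0,L)$ to the disc $|x|<L$. We claim that
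$$
U^{\sigma_{\rm in}}(z)=U_*(z)+O_\prec(1),\qquad|z|\le5. \tag{6.4}
$$
Indeed, by (2.1) and (6.2), replacing the kernel by $\log\max(|z-w|,h^{1/2})$ changes each side by $O_\prec(1)$. The new kernel has Lipschitz constant $h^{-1/2}$, so projecting $\sigma_{\rm in}$ to the real axis costs $O(L^{C_*}h^{1/2})$. On $[-L,L]$ the kernel has size and variation $O(\log N)$. So (6.2) and integration by parts give (6.4). In the strip we also have $U_*(z)=U_*(x)+O(1)$.

Next, if $f$ is analytic and $O(L^C)$ in $|x|\le L/4$, then
$$
\|f\|_{C^4[-3,3]}\le C'\Big(1+\sup_{[1/2,1]}|f|\Big). \tag{6.5}
$$
This is because $f$ differs by $O(1)$ on $|x|\le4$ from a Taylor polynomial of bounded degree, and all norms on such polynomials are equivalent. The exponent $C$ affects only the constant $C'$.

The functions $A(x)=H(x,\gamma(x))$ and $A_1(x)=\partial_yH(x,\gamma(x))$ are analytic and $O(N^C)$ in $|x|\le L/4$. For $\frac12\le x\le1$ the point $(x,\gamma(x))$ lies in $S$, where $\zeta\prec1$. So $A-V_*\prec1$ on this interval, by (6.4). Then (6.5) and (6.3) give
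$$
\|A-V_*\|_{C^4[-3,3]}\prec1,\qquad\sup_{[-3,3]}|A_1|=O(L^{C_*}).
$$
Since $|A_1\tilde y|\le h\Omega\tilde y^2+A_1^2/(h\Omega)$, we obtain in the strip, for $|x|\le3$,
$$
H=A(x)+\tfrac12\Omega\tilde y^2(1+O(h))+O(h),\qquad
\zeta=V_*(x)-U_*(x)+\tfrac12\Omega\tilde y^2(1+O(h))+O_\prec(1). \tag{6.6}
$$
Here $V_*-U_*$ vanishes, except for $x<0$ in the one-sided case, where it equals the right side of (3.2). As $\zeta\ge0$ in that case, we must have $\sin\pi a>0$. This excludes the cusps of orders $\frac32,\frac72,\dots$, as claimed in Section 1.

*Step 3. The field of the distant particles.* By Lemmas 2.1 and 2.2, together with (6.2) and (6.6), the following hold with overwhelming probability.

- (i) All particles in $4\mathcal B$ lie in the strip, and those with $|x_j|\le3$ have $\Omega\tilde y_j^2\prec1$.
- (ii) For $[t_1,t_2]\subset[-L,L]$, the number of particles in $\mathcal B$ with abscissa in $[t_1,t_2]$ is $\int_{t_1}^{t_2}\rho_L+O_\prec(1)$.
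- (iii) In the one-sided case, no particle in $\mathcal B$ has $-3\le x_j\le-L^{-1/2}$.

By (ii), $\mathcal B$ contains at most $L^{C_*}$ particles. So some circle $|z|=r$, with $4\le r\le5$, stays at distance at least $h^{1/2}$ from all of them. On this circle the proof of (6.4) applies to the particles in $\mathcal B$ in place of $\sigma_{\rm in}$. Together with (2.2), this shows that the function
$$
U_{\rm out}(z)=\sum_{z_j\notin\mathcal B}\log|z-z_j|-U^{\sigma_{\rm out}}(z),
$$
which is harmonic in $\mathcal B$, is $O_\prec(1)$ on the circle. Hence it is $O_\prec(1)$ for $|z|\le4$.

Condition on the particles outside $\mathcal B$. Up to a negligible event, we may assume that this bound holds and that (i)–(iii) are conditionally overwhelming. The remaining particles form a gas in $\mathcal B$ with the potential $H-U_{\rm out}$. Put $\tilde A(x)=A(x)-U_{\rm out}(x)$. In the strip, for $|x|\le3$,
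$$
H-U_{\rm out}=\tilde A(x)+\tfrac12\Omega\tilde y^2(1+O(h))+O(h^{1/2}),\qquad\|\tilde A-V_*\|_{C^4[-3,3]}\prec1. \tag{6.7}
$$
In particular $|\tilde A'|\le L^{C_*}$.

*Step 4. Separation of the abscissae.* Given the other particles in $\mathcal B$, the density of $z_j$ is proportional to $|P|^\beta e^{-\beta(H-U_{\rm out})}$, where $\deg P\le L^{C_*}$. Let $|x|\le2$. Let $I_0\ni x$ be an interval of length $L^{-C_*}$ on which $\tilde A$ oscillates by at most $1$, and put $M_0=\max_{I_0}|P|$.

Markov's inequality gives $|P^{(i)}|\le\Lambda_*^iM_0$ on $I_0$ for all $i$, with $\Lambda_*=L^{C_*}$. Hence
$$
|P(z)-P(t)|\le\big(e^{\Lambda_*|z-t|}-1\big)M_0,\qquad t\in I_0,\ z\in\mathbb C.
$$
So $|P|\le2M_0$ on the part of the strip over $I_0$, and $|P|\ge M_0/2$ on the part over a subinterval of length $1/4\Lambda_*$. By (6.7), the density of $x_j$ at $x$, on the event that $z_j$ is in the strip, is $O(\Lambda_*)$. A union bound shows that, with probability $1-O(L^{-1})$,

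- (iv) $|x_i-x_j|\ge L^{-C_*}$ for all pairs of distinct particles in $\mathcal B$ with $|x_j|\le2$.

*Step 5. Decoupling.* Order the particles in $\mathcal B$ by their abscissae. Put $i_\pm=\lfloor\int_{-L}^{\pm1}\rho_L\rfloor$ and $b_\pm=x_{i_\pm}$, and freeze the particles with labels $i\le i_-$ or $i\ge i_+$. In the one-sided case, freeze instead those with $i\ge i_+$ or $x_i\le-L^{-1/2}$, and take $r=L^{-1/2}$. By (ii), $b_\pm=\pm1+O_\prec(K^{-1})$.

Outside a set of frozen configurations of probability $O(L^{-1/2})$, properties (i)–(iv) have conditional probability at least $1-L^{-1/2}$. Fix such a frozen configuration. The free particles form a gas in $\mathcal B\cap\{x\in I\}$. In the coordinates $(x,\tilde y)$, which preserve area, we compare their law with a product measure. Its first factor is the gas on $I$ with the potential
$$
W_1(x)=\tilde A(x)-\sum_{\rm frozen}\log|x-x_j|, \tag{6.8}
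$$
and under its second factor the $\tilde y_i$ are independent centered Gaussians of variance $1/\beta\Omega$.

Consider the set where $\Omega\tilde y_i^2\le h^{-1/2}$ for all free particles and (iv) holds. It has probability $1-O(L^{-1/2})$ under both laws; for the product law this is Step 4 on the line. On this set $\log|z_i-z_j|=\log|x_i-x_j|+O(h^2L^{C_*})$ for every pair that contains a free particle. By (6.7), the ratio of the two densities on this set is $\mathrm{const}\cdot(1+O(L^{C_*}h^{1/2}))$.

The two laws are therefore within $O(L^{-1/2})$ in total variation. In the notation of (1.7) we have $\xi_i=Lx_i$ and $\eta_i=\sqrt{\beta\Omega}\,\tilde y_i$.

*Step 6. The gas (6.8) is admissible.* Condition (A1) follows from (ii). Let $\sum'$ denote the sum over the frozen particles other than $b_\pm$. Up to a constant,
$$
e=(\tilde A-V_*)+\int_{[-L,L]\setminus J}\log|x-t|\,\rho_L(t)\,dt-{\sum}'\log|x-x_j|.
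$$
Integration by parts and (ii) give $e^{(m)}\prec d^{-m}$ for $1\le m\le4$. In the one-sided case we also use that, by (ii) and (iii), there are only $O_\prec(1)$ frozen particles on the left, all with $x_j<-3$. The Hölder bound in (A2) follows from (iv).

Finally, $W_1''=\tilde A''+\sum_{\rm frozen}(x-x_j)^{-2}$. By (ii) and (6.7), $\tilde A''$ and the terms with $|x_j|>2$ add up to $V_2''+O_\prec(1)=O(K)$. The other terms are positive, and one of them is $d^{-2}$. This proves (A3). ∎

We also need the version of this result for gases that already lie on the line.

**Proposition 6.3.** *Let a gas on an interval $D$, with $[-4L,4L]\subset D\subset[-L^C,L^C]$, have a background $\sigma$. Suppose that:*

- *$W$ is analytic and $O(L^C)$ in $|x|\le L$;*
- *$\zeta\prec1$ on $[\frac12,1]$;*
- *$\sigma([t_1,t_2])=\int_{t_1}^{t_2}\rho_L+O(1)$ for all $[t_1,t_2]\subset[-4L,4L]$.*

*Then, on $|x|\le L^{-3/4}$, the gas agrees with a mixture of uniformly admissible gases up to $O(L^{-1/2})$ in total variation.*

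*Proof.* Follow Steps 2–6 with $\gamma=0$, with all ordinates equal to zero, and with $h$ a large negative power of $L$. Step 1 and the statements about $A_1$ and $\tilde y$ are not needed, and the conditional law in Step 5 is exactly the gas (6.8). ∎

## 7. Proof of the Main Theorems

*Construction of $\Pi_\beta[\rho]$.* Let $\mathbf E_L$ denote expectation for the points $\xi_i=Lx_i$ of the reference gas with $\theta=0$ and $n=\lfloor\int_J\rho_L\rfloor$. Let $\mathcal F_L$ be the class of microscopic observables, regarded as functions of the $\xi_i$. It increases with $L$.

Let $L^8\le L_0\le L^{16}$. The reference gas of size $L_0$, written in the coordinate $\xi/L$, satisfies the hypotheses of Proposition 6.3, with the background from Lemma 3.1. By Theorem 3.3,
$$
\mathbf E_{L_0}F-\mathbf E_LF=O((\log L)^{-1/2}),\qquad F\in\mathcal F_L.
$$
For $L\le L'\le L^2$, comparing both sizes with $L_0=L'^8$ gives the same bound for $\mathbf E_{L'}F-\mathbf E_LF$. These errors are summable along the sequence $L^{2^j}$. Hence $\mathbf E_\infty F=\lim_{L'\to\infty}\mathbf E_{L'}F$ exists, and
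$$
|\mathbf E_LF-\mathbf E_\infty F|\le C(\log L)^{-1/2},\qquad F\in\mathcal F_L. \tag{7.1}
$$

Apply this to $F_t=\exp(-t\sum\varphi(\xi_i))$, where $0\le\varphi\in C_c^1(\mathbb R)$. The bound is uniform in $0<t\le1$, so $\mathbf E_\infty F_t\to1$ as $t\to0$. The point processes are therefore tight, and their Laplace functionals converge. We define $\Pi_\beta[\rho]$ to be their limit.

To obtain its density at infinity, take $L=(t+1)^4$. Let $\varphi$ approximate $\mathbf 1_{[0,t]}$ from above or below, with transitions of unit length. Under $\mathbf E_L$ we have $\sum\varphi(\xi_i)=\int\varphi\rho+O_\prec(1)$ with overwhelming probability. By (7.1), with a bump function $\Psi$, the same estimate holds for $\Pi_\beta[\rho]$ with probability tending to $1$. So the number of points in $[0,t]$ is asymptotic to $\int_0^t\rho$.

Finally, if $|s-s'|\le1/L$, then the reference gas for $\xi^a+s'$ is admissible for $\xi^a+s$. By Theorem 3.3 and (7.1), the law of $\Pi_\beta[\xi^a+s]$ is continuous in $s$.

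*Convergence of the planar gas.* Let $0\le f\in C_c^1(\mathbb R^2)$, and put
$$
\varphi(\xi)=-\log\int e^{-f(\xi,\eta)}\,\frac{e^{-\eta^2/2}}{\sqrt{2\pi}}\,d\eta,\qquad F=\exp\Big(-\sum_i\varphi(\xi_i)\Big).
$$
Then $0\le\varphi\in C_c^1(\mathbb R)$, and $\mathbf E_\infty F$ is the Laplace functional of $\widehat\Pi_\beta[\rho]$ at $f$.

By Proposition 6.2, $\mathbf E\exp(-\int f\,dX_N)$ equals, up to $O(L^{-1/2})$, the expectation of $F$ in a mixture of admissible gases. By Theorem 3.3 and (7.1), with $L=N^\kappa$,
$$
\mathbf E\exp\Big(-\int f\,dX_N\Big)=\mathbf E_\infty F+O\big((\log N)^{-1/2}\big).
$$
In Case 1 this is Theorem 1.1. In Case 2 it gives Theorem 1.2, by the continuity in $s$. In Case 3 it gives the convergence in Theorem 1.4. ∎

## 8. Identification of the Universal Limits

To identify $\Pi_\beta[\rho]$ it suffices to find one solvable gas on $\mathbb R$, with $W=Nv/2$, to which Proposition 6.3 applies with $L=N^\kappa$. By Theorem 3.3 and (7.1), such a gas converges to $\Pi_\beta[\rho]$ in the variable $\xi$.

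For $n=N$ we take $\sigma=N\mu_v$, where $\mu_v$ is the equilibrium measure of $v$. The hypotheses then follow from the variational conditions for $\mu_v$ and the Taylor expansion of its density. We also use that locally uniform convergence of kernels implies convergence of determinantal processes.

*The sine process.* For $v=x^2/2$, at the origin, the profile is $\rho\equiv1$. Valkó and Virág [VV] proved that this gas, rescaled to unit density, converges to $\mathrm{Sine}_\beta$. This completes the proof of Theorem 1.4.

*The cusp.* Let $v=\frac1{20}x^4-\frac4{15}x^3+\frac15x^2+\frac85x$. Its equilibrium density is $\frac1{10\pi}(2+x)^{1/2}(2-x)^{5/2}$, so at $x=2$, after reflection, the profile is $\xi^{5/2}\mathbf 1_{\xi>0}$. For $\beta=2$, [CV, Theorem 1.7] states that the kernel at this point, on the scale $\mathrm{const}\cdot N^{-2/7}$, converges locally uniformly to $K^{\mathrm{crit,III}}(u,v;0,0)$. This gives the second part of Theorem 1.3.

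*The double point.* Let $v=\frac14x^4-x^2$, the critical potential of [BI]. Its equilibrium density is $\frac1{2\pi}x^2\sqrt{4-x^2}$, so $\ell=(\pi/N)^{1/3}$. Let $\omega$ now denote the arcsine law on $[-2,2]$, whose density at $0$ is $1/2\pi$. Choose $n=N+m$ with $m=2\pi s/\ell+O(1)$, and let $\sigma$ be the positive part of $N\mu_v+m\omega$.

The negative part lies within $O(N^{-1/3})$ of $0$ and within $O(N^{-2/3})$ of $\pm2$. It has mass $O(1)$ and potential $O(\log N)$. So $\zeta=O(\log N)$ on $[-2,2]$, and at distance $d$ from this interval
$$
\zeta\ge cNd^{3/2}-C|m|d^{1/2}-C\log N\ge-C\log N .
$$
Thus $\sigma$ is a background, and Proposition 6.3 applies with $\rho=\xi^2+s$.

For $\beta=2$ we use the theorem of Bleher and Its in the form [CK, Theorem 2.1]. For this potential it states that, if $mN^{-1/3}\to t$, the kernel in the variable $u=(n/4)^{1/3}x$ converges locally uniformly to $K^{\mathrm{II}}(u,v;2^{-1/3}t)$. Here $t=2\pi^{2/3}s$ and $u\sim(\pi/4)^{1/3}\xi$. Theorem 1.3 is proved. ∎

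## Appendix A. Proof of Lemma 3.2

In the two-sided case let $T(x)=t_1x/(1+t_2x)$ map $\pm1$ to $b_\pm$. In the one-sided case let $T(x)=b_+x$, so that $t_1=b_+$ and $t_2=0$. Then $t_1-1$ and $t_2$ are $O_\prec(K^{-1})$. Since
$$
Tx-Tt=\frac{t_1(x-t)}{(1+t_2x)(1+t_2t)},
$$
the points $T^{-1}x_i$ form a gas with the potential $\widehat W=W\circ T+(n-1+2/\beta)\log(1+t_2x)$.

Let $\widehat J$, $\widehat V$ and $\widehat w$ refer to the normalized interval, and put $\tilde\rho=(\rho_L\circ T)\,T'$. Changing variables in (3.1) and using (A1), we get on $\widehat J$
$$
\widehat W=\int_{\widehat J}\log|x-t|\,\tilde\rho(t)\,dt-\log\widehat w+e\circ T+c_1\log(1+t_2x)+\mathrm{const},\qquad c_1\prec1. \tag{A.1}
$$
In the two-sided case, $\tilde\rho-\rho_L$ is $O_\prec(1)$ in $C^5[-1,1]$. In the one-sided case, the integral equals $b_+^{\alpha+1}\widehat V$, and in this form (A.1) holds for $x<0$ as well. In both cases (A2) follows.

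Condition (A3) follows from $\widehat W''=(W''\circ T)T'^2+(W'\circ T)T''+O_\prec(K^{-1})$, because $T''\prec K^{-1}$ and $W'\prec d^{-1}+K\log(3/d)$.

By (3.5), $\varphi(Tx)-\varphi(x)\prec K^{-1}\min(L|x|,\delta_1^3/|x|)$. On $\mathcal R$, the sum of the right side over the particles is $O_\prec(\delta_1^3+L^{1/2}K^{-1})$, which is $O(\delta)$. This proves the statement on observables.

For the phase, let $\mathsf T_j$ be the Chebyshev polynomials. On $[-1,1]$ we have $\log|x-t|=-\log2-\sum_{j\ge1}\frac2j\mathsf T_j(x)\mathsf T_j(t)$, and $\vartheta(\mathsf T_j)=\pi^{-1}\sin(j\pi/2)$. Summing the series gives
$$
\vartheta(\log|\cdot-t|)=-\tfrac12\operatorname{sign}t,\qquad0<|t|\le1. \tag{A.2}
$$
Since $T(0)=0$, applying $\vartheta$ to (A.1) gives (3.7). ∎

## Appendix B. Proof of Lemma 6.1

Here $|m|\le C/\ell$ and $N\asymp\ell^{-a-1}$. The boundary $\partial S$ consists of finitely many analytic arcs. Near $p$, each of the two components of $\mathcal U\setminus S$ is bounded by one of them.

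Let $G=U^\omega+\mathrm{const}$ be the Green function of the exterior of $S$ with pole at infinity, extended by zero. By Schwarz reflection, $\omega$ has a bounded analytic density on each arc, and $G\le C\operatorname{dist}(z,S)$.

Off $S$, and near it, $\zeta_0$ solves $\Delta\zeta_0=\frac12\Delta Q>0$ with zero Cauchy data on the arcs. It therefore coincides with the analytic solution of this Cauchy problem, which is comparable to the squared distance from the arc. Since $\zeta_0$ is lower semicontinuous and positive off $S$, we get $\zeta_0\ge c\operatorname{dist}(z,S)^2$ on bounded sets. Hence, on bounded sets,
$$
N\zeta_0-mG\ge-Cm^2/N\ge-C. \tag{B.1}
$$

Put $\eta=C_1\ell^a$. Discard the part of $\omega$ in the disc $|z|<C_2\ell$. Spread the rest uniformly along the inner normal segments of length $\eta$, and call the result $\tilde\omega$.

If $C_2$ is large in terms of $C_1$, these segments lie in $S$, by (1.3). The density of $\tilde\omega$ is $O(1/\eta)$, so $|m|\tilde\omega\le N\mu$ when $C_1$ is large. Thus $\sigma=N\mu+m\tilde\omega$ is positive and has density $O(N)$. Also, $\tilde\omega$ gives mass $O(r)$ to discs of radius $r$.

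The discarded part of $m\omega$ has mass $O(1)$ and potential $O(\log N)$. The spreading changes the potential of $m\omega$ by $O(|m|\eta\log N)=o(1)$. Therefore $\sigma(\mathbb C)=n+O(1)$, and on bounded sets
$$
\zeta=N\zeta_0-mG+O(\log N).
$$
Together with (B.1), this shows that $\sigma$ is a background.

Finally, the projection of $\omega|_{\mathcal U}$ to the real axis has density $\omega_0+O(x)$. So $m\tilde\omega$ contributes $m\ell\omega_0(\xi_2-\xi_1)+O(1+\ell N^{2c_0})$ to the left side of (6.2). This proves (6.2) for small $c_0$. ∎

## References

[AHM] Y. Ameur, H. Hedenmalm, and N. Makarov, Fluctuations of eigenvalues of random normal matrices, *Duke Math. J.* **159**, 31–81 (2011).

[AKMW] Y. Ameur, N.-G. Kang, N. Makarov, and A. Wennman, Scaling limits of random normal matrix processes at singular boundary points, *J. Funct. Anal.* **278**, 108340 (2020).

[Am] Y. Ameur, A localization theorem for the planar Coulomb gas in an external field, arXiv:1907.00923.

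[AR] Y. Ameur and J. L. Romero, The planar low temperature Coulomb gas: separation and equidistribution, arXiv:2010.10179.

[As] T. Assiotis, Uniqueness for DLR equations of Sine$_\beta$, arXiv:2609.06832.

[BBLM] F. Balogh, M. Bertola, S.-Y. Lee, and K. T-R McLaughlin, Strong asymptotics of the orthogonal polynomials with respect to a measure supported on the plane, *Commun. Pure Appl. Math.* **68**, 112–172 (2015).

[BEY] P. Bourgade, L. Erdős, and H.-T. Yau, Universality of general β-ensembles, *Duke Math. J.* **163**, 1127–1190 (2014).

[BH] P. Bourgade and J. Huang, Loop equations characterize random matrix statistics, arXiv:2607.07617.

[BI] P. Bleher and A. Its, Double scaling limit in the random matrix model: the Riemann–Hilbert approach, *Commun. Pure Appl. Math.* **56**, 433–516 (2003).

[Bl] H.-P. Blatt, On the distribution of simple zeros of polynomials, *J. Approx. Theory* **69**, 250–268 (1992).

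[CK] T. Claeys and A. B. J. Kuijlaars, Universality of the double scaling limit in random matrix models, *Commun. Pure Appl. Math.* **59**, 1573–1603 (2006).

[CV] T. Claeys and M. Vanlessen, Universality of a double scaling limit near singular edge points in random matrix models, *Commun. Math. Phys.* **273**, 499–532 (2007).

[EY] L. Erdős and H.-T. Yau, Gap universality of generalized Wigner and β-ensembles, *J. Eur. Math. Soc.* **17**, 1927–2036 (2015).

[HW] H. Hedenmalm and A. Wennman, Planar orthogonal polynomials and boundary universality in the random normal matrix model, *Acta Math.* **227**, 309–406 (2021).

[Jo] K. Johansson, On fluctuations of eigenvalues of random Hermitian matrices, *Duke Math. J.* **91**, 151–204 (1998).

[KLY] T. Krüger, S.-Y. Lee, and M. Yang, Local statistics in normal matrix models with merging singularity, arXiv:2306.12263.

[KR] S. Karlin and Y. Rinott, Classes of orderings of measures and related correlation inequalities. I, *J. Multivariate Anal.* **10**, 467–498 (1980).

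[LBW] S.-Y. Lee, E. Bettelheim, and P. Wiegmann, Bubble break-off in Hele-Shaw flows: singularities and integrable structures, *Physica D* **219**, 22–34 (2006).

[Ne] C. M. Newman, Normal fluctuations and the FKG inequalities, *Commun. Math. Phys.* **74**, 119–128 (1980).

[Sa1] M. Sakai, Regularity of a boundary having a Schwarz function, *Acta Math.* **166**, 263–297 (1991).

[Sa2] M. Sakai, Regularity of free boundaries in two dimensions, *Ann. Scuola Norm. Sup. Pisa* (4) **20**, 323–339 (1993).

[ST] E. B. Saff and V. Totik, *Logarithmic Potentials with External Fields*, Springer, 1997.

[TBAZW] R. Teodorescu, E. Bettelheim, O. Agam, A. Zabrodin, and P. Wiegmann, Normal random matrix ensemble as a growth problem, *Nucl. Phys. B* **704**, 407–444 (2005).

[VV] B. Valkó and B. Virág, Continuum limits of random matrices and the Brownian carousel, *Invent. Math.* **177**, 463–508 (2009).
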